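\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{A Selberg integral for plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Selberg integral is the integral of a power of the discriminant over
real stable binary forms. We prove an analogue for ternary forms of
arbitrary degree. The integrand contains the discriminant of a plane curve
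to the power $-1/6$ and three free exponents, and the integral is a product
of gamma functions. We also obtain Dixon--Anderson, Mehta and AFLT-type
integrals for plane curves. The proof combines a second-order differential
equation for the discriminant with a degeneration to the integrand of the
$\mathrm A_n$ Selberg integral.
\end{abstract}

\maketitle

\section{Introduction}

In 1944 Selberg \cite{Sel} evaluated the integral
\begin{align}\label{Eq_Selberg}
S_n(\alpha,\beta;\gamma)&:=\int\limits_{0<t_1<\dots<t_n<1}
\prod_{i=1}^n t_i^{\alpha-1}(1-t_i)^{\beta-1}\,\abs{\Delta(t)}^{2\gamma}\,\dd t\\
&\hphantom{:}=\prod_{j=1}^n
\frac{\Gamma(\alpha+(j-1)\gamma)\Gamma(\beta+(j-1)\gamma)\Gamma(j\gamma)}
{\Gamma(\alpha+\beta+(n+j-2)\gamma)\Gamma(\gamma)},\notag
\end{align}
where $\Delta(t):=\prod_{i<j}(t_i-t_j)$ and the parameters have positive
real part. Much later work has asked how far this formula extends
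\cite{FW}. Tarasov and Varchenko \cite{TV} and Warnaar \cite{War} found
Selberg integrals for $\mathrm A_2$ and $\mathrm A_n$. Alba, Fateev,
Litvinov and Tarnopolsky (AFLT) \cite{AFLT} inserted two Jack polynomials.
Albion, Rains and Warnaar \cite{ARW,ARW2} combined these directions and
lifted them to the elliptic level, and the problem of inserting $n+1$
partitions, left open in \cite{ARW}, is treated in \cite{Rank,Ward}.

All of these are integrals over configurations of points on a line or an
elliptic curve. In this paper the points on a line are replaced by a curve
in the plane.

A real form is \emph{stable} if it does not vanish when all its variables
lie in the open upper half-plane. The stable binary forms with $f(1,1)=1$
are the products $\prod_i(t_ix_1+(1-t_i)x_2)$ with $0\le t_i\le1$. Hence
\[
S_n(\alpha,\beta;\gamma)=\int f(1,0)^{\alpha-1}f(0,1)^{\beta-1}
\abs{\disc f}^{\gamma-1/2}\,\dd f,
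\]
where the integral is over these forms and $\dd f$ is Lebesgue measure on
the coefficients, one of which is omitted.

This expression makes sense for ternary forms. Let $\Disc f$ be the
discriminant of a ternary form $f$ of degree $n$. It is the primitive
integer polynomial of degree $3(n-1)^2$ in the coefficients which vanishes
when the curve $f=0$ is singular. Let $\mathcal S_n$ be the set of stable
ternary forms of degree $n$ with $f(1,1,1)=1$, a set of dimension $n(n+3)/2$.
Our first main result is the following.

\begin{theorem}[Selberg integral for plane curves]\label{Thm_Selberg}
Let $n\ge1$, $\gamma=5/6$ and $\operatorname{Re}(\alpha_i)>0$ for
$i=1,2,3$. Then
\begin{multline*}
\int_{\mathcal S_n}f(1,0,0)^{\alpha_1-1}f(0,1,0)^{\alpha_2-1}
f(0,0,1)^{\alpha_3-1}\,\abs{\Disc f}^{-1/6}\,\dd f\\
=\prod_{j=1}^n\frac{\Gamma(\alpha_1+(j-1)\gamma)\Gamma(\alpha_2+(j-1)\gamma)
\Gamma(\alpha_3+(j-1)\gamma)\,\Gamma(j\gamma)\,\Gamma(\gamma)^{j-2}}
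{\Gamma(\alpha_1+\alpha_2+\alpha_3+(2n+j-3)\gamma)}.
\end{multline*}
\end{theorem}

For $n=1$ this is Dirichlet's integral. We know of no earlier gamma-product
evaluation involving the discriminant of plane curves of arbitrary degree.

Theorem~\ref{Thm_Selberg} follows from a stronger statement. Let $H_n$ be
the set of \emph{hyperbolic} forms, that is, real forms $f(x,y,z)$ of degree
$n$, monic in $z$, such that $f(x,y,\cdot)$ has only real roots for all real
$x,y$. The restrictions of $f$ to two lines through $(0:0:1)$ are the monic
real-rooted polynomials
\[
p(z):=f(1,0,z)\quad\text{and}\quad q(z):=f(0,1,z).
\]

\begin{theorem}[Dixon--Anderson integral for plane curves]\label{Thm_DA}
Let $n\ge1$ and $\gamma=5/6$. For every measurable $\Phi\ge0$,
\begin{equation}\label{Eq_DA}
\int_{H_n}\Phi(p,q)\abs{\Disc f}^{-1/6}\,\dd f
=\prod_{j=1}^n\frac{\Gamma(\gamma)^j}{\Gamma(j\gamma)}
\iint\Phi(p,q)\abs{\disc p}^{1/3}\abs{\disc q}^{1/3}\,\dd p\,\dd q,
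\end{equation}
where $p$ and $q$ on the right range over the monic real-rooted polynomials
of degree $n$.
\end{theorem}

This evaluates the $\binom n2$-fold integral over all hyperbolic curves
through $2n$ given points on two lines, for almost every choice of the
points. In terms of the roots $a$ of $p$ we have
$\abs{\disc p}^{1/3}\dd p=\abs{\Delta(a)}^{2\gamma}\dd a$. Every integral of
Selberg type at $\gamma=5/6$ therefore has a counterpart for plane curves.
For example, if $b$ denotes the roots of $q$, Mehta's integral \cite{FW} gives
\[
\int_{H_n}\mathrm e^{-\sum_i(a_i^2+b_i^2)/2}\abs{\Disc f}^{-1/6}\,\dd f
=(2\pi)^n\prod_{j=1}^n\Gamma(j\gamma)\Gamma(\gamma)^{j-2}.
\]

To state an AFLT-type integral, attach two alphabets $s,t$ to
$f\in\mathcal S_n$ by
\[
f(z-1,z,0)=f(1,1,0)\prod_{i=1}^n(z-s_i),\qquad
f(z,z,z-1)=\prod_{i=1}^n(z-t_i).
\]
Write $P_\la$ for the Jack polynomial $P_\la^{(1/\gamma)}$, use plethystic
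notation as in \cite{ARW}, and let $\langle\cdot\rangle$ be the normalised
average with respect to the integrand of Theorem~\ref{Thm_Selberg}.

\begin{corollary}[AFLT integral for plane curves]\label{Cor_AFLT}
Let $\beta=\alpha_1+\alpha_2+(n-1)\gamma$. For partitions $\la,\mu,\nu,\pi$,
\[
\big\langle P_\la[s]\,P_\mu[s+\alpha_2/\gamma-1]\,P_\nu[t]\,
P_\pi[t+\beta/\gamma-1]\big\rangle
=A_{\la\mu}(\alpha_1,\alpha_2)\,A_{\nu\pi}(\alpha_3,\beta),
\]
where, for any $m\ge l(\mu)$,
\begin{multline*}
A_{\la\mu}(\alpha,\beta):=P_\la[n]P_\mu[n+\beta/\gamma-1]
\prod_{i=1}^n\frac{(\alpha+(n-i)\gamma)_{\la_i}}
{(\alpha+\beta+(2n-m-i-1)\gamma)_{\la_i}}\\
\times\prod_{i=1}^n\prod_{j=1}^m
\frac{(\alpha+\beta+(2n-i-j-1)\gamma)_{\la_i+\mu_j}}
{(\alpha+\beta+(2n-i-j)\gamma)_{\la_i+\mu_j}}.
\end{multline*}
\end{corollary}

Unlike in \eqref{Eq_Selberg}, the exponent of the discriminant is fixed. In
Theorem~\ref{Thm_DA} it cannot be replaced by a free parameter.

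\begin{proposition}\label{Prop_rigid}
Let $n\ge3$ and $\sigma>-1/6$. There is no $\kappa$ for which the image of
the measure $\abs{\Disc f}^\sigma\dd f$ on $H_n$ under $f\mapsto(p,q)$ is
proportional to $\abs{\disc p\,\disc q}^{\kappa}\dd p\,\dd q$.
\end{proposition}

The closest earlier results are the following. The model for
Theorem~\ref{Thm_DA} is the integral of Dixon \cite{Dix} and Anderson
\cite{And}, and the passage to Theorem~\ref{Thm_Selberg} follows Anderson's
idea of first integrating over a fibre. The dependence on the $\alpha_i$ is
that of the matrix Dirichlet integral \cite{OR}, where $\gamma=1/2$, although
our integral is not a matrix integral. In one variable the density
$\abs{\disc f}^{-1/6}\dd f$ occurs in Forrester's generalisation \cite{For} of
the Dixon--Anderson integral. Finally, $(4a^3+27b^2)^{-1/6}$ is a classical
solution of the Tricomi equation $(3\partial_a^2+a\partial_b^2)F=0$, see
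\cite{BG}. The differential equation at the centre of our proof extends this
fact from the cusp to plane curves of any degree.

Section~\ref{Sec_prelim} collects the results we use. In
Section~\ref{Sec_int} we prove integrability by degenerating to the
$\mathrm A_n$ Selberg integrand. Section~\ref{Sec_PDE} derives the
differential equation and shows that it holds across the singular curves.
The main results are proved in Section~\ref{Sec_proofs}, and
Section~\ref{Sec_open} lists some open problems.

\section{Preliminaries}\label{Sec_prelim}

For $n=1$ Theorem~\ref{Thm_DA} is trivial. For $n=2$, completing the square
in $z$ reduces it to Euler's beta integral. Until Section~\ref{Sec_Selberg}
we assume that $n\ge3$. We write $V_n$ for the space of complex ternary
forms of degree $n$, and usually set $y=1$, so that
$f=\sum c_{ij}x^iz^j$.

\subsection{Hyperbolic forms}\label{Sec_hyp}

Let $f(x,z)$ be a real polynomial, monic in $z$ and real-rooted for $x$ in
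an open interval. By Rellich's theorem \cite{Rel},
$f=\prod_i(z-z_i(x))$ with real analytic $z_i$. This has two consequences
over the interval.
\begin{enumerate}
\item[(H1)] A multiple root of $f(x,\cdot)$ is a singular point of the curve.
\item[(H2)] If a real singular point $(x_0,z_0)$ is not a node, then for
some real $m$ the polynomial $f(x_0+\xi,z_0+m\xi+\eta)$ contains no monomial
$\xi^i\eta^j$ with $i+2j<4$.
\end{enumerate}
For (H2), let $m$ be the slope of one branch and give $\xi,\eta$ the weights
$1,2$. That branch contributes weight at least $2$. So does a second branch
tangent to it, and so do any two further branches together.

The set $H_n$ is closed, and by (H1) its indicator function is locally
constant where $\Disc f\ne0$. The map $f\mapsto(p,q)$ is proper on $H_n$.
Indeed, the sum of the squares of the roots of $f(x,y,\cdot)$ is a
nonnegative quadratic form in $x,y$ whose diagonal coefficients are
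determined by $p$ and $q$.

We also use two classical theorems. By Helton and Vinnikov \cite{HV,LPR},
every $f\in H_n$ is $\det(z+xA+yB)$ for real symmetric matrices $A,B$.
A real form $f$ is hyperbolic with respect to $e$ if $f(e)\neq0$ and
$f(ze-v)$ is real-rooted in $z$ for all real $v$. By G\aa rding \cite{Gar},
the $v$ for which all these roots are positive form an open convex cone, and
$f$ is hyperbolic, with the same cone, with respect to each of them. The
stable forms are those with such a cone containing the open positive orthant.

\subsection{Two degenerations of the discriminant}

Write $f=\sum_{j=0}^nx^{n-j}f_j(z)$, where $f_j$ is regarded as a binary
form of degree $j$.

\begin{lemma}\label{Lem_GKZ}
Under $f_j\mapsto\eps^{(n-j)^2}f_j$, the coefficient of the lowest power of
$\eps$ in $\Disc f$ is $\pm G$, where
\begin{equation}\label{Eq_G}
G:=\prod_{j=1}^{n-1}\Res(f_j,f_{j+1})\prod_{j=2}^{n-1}(\disc f_j)^2.
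\end{equation}
Under $c_{ij}\mapsto\eps^{i^2+ij+j^2}c_{ij}$ it is
$\pm\prod c_{ij}^{d_{ij}}$. Here $d_{ij}$ is $0$ at the vertices of the
Newton triangle, $1$ at its other boundary points and $6$ at its interior
points.
\end{lemma}

\begin{proof}
We use the principal determinant of a lattice polygon
\cite[Chapter 10, \S1]{GKZ}. For a smooth polygon it is the product of the
discriminants of all faces, a vertex contributing its coefficient. Under a
convex weight, its lowest term is, up to sign, the product of the principal
determinants of the cells of the induced subdivision, provided the points of
each cell generate the lattice.

The first weight cuts the triangle into one unit triangle and $n-1$
trapezia of height one, whose discriminants are the resultants in
\eqref{Eq_G}. The second cuts it into unit triangles, of which $1$, $3$ or
$6$ meet at each lattice point. It remains to divide by the contributions of
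the vertices and sides of the Newton triangle. A side cut into unit segments
contributes the product of the squares of its inner coefficients.
\end{proof}

\subsection{Singular integrals}

The semicontinuity theorem of Demailly and Koll\'ar \cite[Theorem 0.2]{DK}
implies the following. Let $\varphi_\eps$ be plurisubharmonic functions
converging to $\varphi_0$ in $L^1_{\rm loc}$, and suppose that
$\mathrm e^{-2c\varphi_0}$ is integrable near a compact set $K$ for some
$c>1$. Then the integrals of $\mathrm e^{-2\varphi_\eps}$ over some
neighbourhood of $K$ are bounded for small $\eps$.

The next two lemmas transfer such bounds to real integrals. For an ideal
$\mathfrak a$ with given generators $g_k$, put
$\abs{\mathfrak a}:=\max_k\abs{g_k}$.

\begin{lemma}\label{Lem_real}
Let $K\subset\R^d$ be compact, and let $\mathfrak a_1,\dots,\mathfrak a_l$ be
nonzero ideals with real analytic generators defined on a complex
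neighbourhood $K'$ of $K$. Uniformly for $\sigma_1,\dots,\sigma_l$ in a
bounded set,
\[
\int_K\prod_i\abs{\mathfrak a_i}^{-\sigma_i}\le
C\int_{K'}\prod_i\abs{\mathfrak a_i}^{-2\sigma_i}.
\]
\end{lemma}

\begin{proof}
Principalise the ideals by blowing up real centres \cite{Hir}. The real
preimage of $K$ is covered by finitely many cubes, in whose coordinates the
ideals and the Jacobian are monomials up to units. On such a cube the real
integrand is comparable to $\prod_j\abs{y_j}^{k_j-1}$, with $k_j$ affine in
the $\sigma_i$. On the corresponding polydisc the complex integrand is
comparable to $\prod_j\abs{y_j}^{2k_j-2}$. Both integrals are comparable to
$\prod_j1/k_j$ if all $k_j>0$, and are infinite otherwise.
\end{proof}

\begin{lemma}\label{Lem_UI}
Let $F(y,\eps)$ be real analytic near $K\times\{0\}$. Suppose that
$\abs{F(\cdot,0)}^{-2\sigma}$ is integrable on a complex neighbourhood of $K$
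for some $\sigma>1/6$. Then the functions $\abs{F(\cdot,\eps)}^{-1/6}$ are
uniformly integrable on $K$ along some sequence $\eps\downarrow0$.
\end{lemma}

\begin{proof}
Fix $\sigma'\in(1/6,\sigma)$. By semicontinuity, the complex integral of
$\abs\eps^{2\delta-2}\abs F^{-2\sigma'}$ over $(y,\eps)$ is $O(1/\delta)$ as
$\delta\downarrow0$. By Lemma~\ref{Lem_real}, so is the real integral of
$\abs\eps^{\delta-1}\abs F^{-\sigma'}$. Hence
$\int_K\abs{F(\cdot,\eps)}^{-\sigma'}$ is bounded along some sequence
$\eps\downarrow0$.
\end{proof}

\section{Integrability and the $\mathrm A_n$ Selberg integrand}\label{Sec_int}

\begin{proposition}\label{Prop_int}
\textup{(i)} For some $\sigma>1/6$, both $\abs G^{-2\sigma}$ and
$\abs{\Disc}^{-2\sigma}$ are locally integrable on $V_n$.

\textup{(ii)} Attach positive integers $w_{ij}$ to some of the coefficients,
and let $N:=\max\abs{c_{ij}}^{1/w_{ij}}$ over these. Then
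$\abs{\Disc}^{-1/3}N^{-2\kappa}$ is locally integrable on $V_n$ for
$0\le\kappa<\sum w_{ij}(1-d_{ij}/6)$.
\end{proposition}

\begin{proof}
(i) The polynomial $G$ is homogeneous in each $f_j$, of degree less than
$6(j+1)$. It therefore suffices to prove integrability on the product of the
corresponding projective spaces. By $\mathrm{SL}_2$-invariance we may take
all $f_j$ monic, with roots $t^{(j)}$. In these variables
$\abs G^{-1/3}$ times the volume form is locally bounded by a multiple of
the square of
\[
\prod_{j=1}^n\abs{\Delta(t^{(j)})}^{1/3}
\prod_{j=1}^{n-1}\prod_{a,b}\abs{t_a^{(j)}-t_b^{(j+1)}}^{-1/6}.
\]
This is the interaction in the $\mathrm A_n$ Selberg integral \cite{War} at
coupling $1/6$.

Blowing up the diagonals shows that $\prod\abs{y_a-y_b}^{2\kappa_{ab}}$ is
locally integrable if $\abs I-1+\sum_{\{a,b\}\subset I}\kappa_{ab}>0$ for
every set $I$ of at least two variables. If $I$ contains $k_j$ variables from
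$t^{(j)}$, this quantity is
\[
\frac56\sum_jk_j-1+\frac16\Big(\sum_jk_j^2-\sum_jk_jk_{j+1}\Big).
\]
It is positive because the Cartan matrix of $\mathrm A_n$ is positive
definite. All our inequalities are strict, so they persist for some
$\sigma>1/6$.

Lemma~\ref{Lem_GKZ} and semicontinuity now show, after decreasing $\sigma$
slightly, that $\abs{\Disc}^{-2\sigma}$ is integrable near the origin. By
homogeneity it is locally integrable everywhere.

(ii) Let $\sigma_1<1/6$ and $\kappa_1<\sum w_{ij}(1-d_{ij}/6)$. Summing over
dyadic values of $N$ shows that
$\prod\abs{c_{ij}}^{-2\sigma_1d_{ij}}N^{-2\kappa_1}$ is locally integrable.
An invertible diagonal map changes $N$ only by a bounded factor. So the
second degeneration of Lemma~\ref{Lem_GKZ} shows, as before, that
$\abs{\Disc}^{-2\sigma_1}N^{-2\kappa_1}$ is locally integrable. For small
$\delta>0$ choose $\kappa_1=\kappa/(1-\delta)$ and
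$(1-\delta)\sigma_1+\delta\sigma=1/6$, and apply H\"older's inequality
with (i).
\end{proof}

\section{A differential equation for the discriminant}\label{Sec_PDE}

\subsection{A larger space of polynomials}\label{Sec_U}

Our operator differentiates in directions of degree greater than $n$, so we
first enlarge the space of forms. Put $r:=(n-1)^2$ and $M:=3r+n+1$, and
consider
\[
f=z^n+\sum_{0\le i<M}\ \sum_{0\le j<n}c_{ij}x^iz^j.
\]
Give $c_{ij}$ the \emph{weight} $n-i-j$, and call it a \emph{lower},
\emph{top} or \emph{upper} coefficient according as its weight is positive,
zero or negative. The top coefficients are those of $p$. The $c_{0j}$ are
those of $q$. The forms of degree $n$ are the $f$ whose upper coefficients
vanish.

Let the top coefficients range over a small polydisc about a polynomial $p$
with simple real roots. Let the lower coefficients range over an arbitrarily
large polydisc about $0$. If the upper coefficients vanish and $R$ is large,
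then for $\abs x\ge R$
\begin{equation}\label{Eq_star}
\text{$f(x,\cdot)$ and $f_z(x,\cdot)$ have simple roots, and
$f_x(x,\cdot)$ and $f_z(x,\cdot)$ have no common root.}
\end{equation}
Let the upper coefficients range over a polydisc about $0$ so small that
\eqref{Eq_star} still holds for $\abs x=R$. Denote the product of the three
polydiscs by $U$, and its real part by $U_\R$.

Each $f\in U$ has $r$ critical points $P_i=(x_i,z_i)$ with $\abs{x_i}<R$,
counted with multiplicity. Put
\[
u_i:=f(P_i),\qquad D(f):=\prod_{i=1}^ru_i,\qquad
\chi_f(x):=\prod_{i=1}^r(x-x_i).
\]
Both $D$ and $\chi_f$ are holomorphic in $f$. On forms of degree $n$,
Poisson's formula for the resultant \cite[Chapter 13]{GKZ} shows that
$\Disc f/D(f)$ is a nonvanishing function of $p$ alone.

Let $\zeta_k(x)$ be the roots of $f_z(x,\cdot)$ and set
$h_k(x):=f(x,\zeta_k(x))$. The $x_i$ are the zeros of the $h_k'$. Call $f$
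\emph{generic} if the $x_i$ are distinct and each $f_z(x_i,\cdot)$ has simple
roots. Generic $f$ are dense. Indeed, the $h_k'$ are distinct functions for
a general homogeneous $f$, hence on a dense subset of $U$, and it then
suffices to add a general small multiple of $x$.

At nondegenerate critical points, with Hessian matrices $\mathsf H_i$,
\begin{equation}\label{Eq_du}
\dd u_i(g)=g(P_i),\qquad
\dd^2u_i(g,g')=-\nabla g(P_i)^{\mathsf T}\mathsf H_i^{-1}\nabla g'(P_i).
\end{equation}
The $\dd u_i$ are linearly independent, since $M>r$ and each vertical line
contains fewer than $n$ critical points. In particular the $u_i$ are distinct
for general $f$. As $D$ is monic in $c_{00}$, it has no repeated factor.

\subsection{The operator}

Define the Bezoutian
\[
B_x(z,z'):=\frac{f_z(x,z)f(x,z')-f(x,z)f_z(x,z')}{z'-z}
\]
and, for $P=(x,z)$ and $P'=(x',z')$,
\begin{gather*}
Q(P,P'):=\frac{x'B_x(z,z')-xB_{x'}(z,z')}{x'-x},\qquad
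v(P):=\frac x3\big(\Theta(P)+f_{xzz}(P)\big)-\frac16f_{zz}(P),\\
\Theta(P):=\frac1{2\pi\mathrm i}\oint_{\abs{x'}=R}\ \sum_k
\frac{f_z(x',z)}{z-\zeta_k(x')}\,\frac{h_k''(x')}{h_k'(x')}\,
\frac{\dd x'}{x'-x}.
\end{gather*}
The polynomial $Q$ is symmetric in $P$ and $P'$. Replace $Q$ and $v$ by their
remainders modulo $x^{n+1}\chi_f(x)^3$, and likewise in $x'$. This changes
neither their values and first derivatives in each argument at critical
points, nor the restrictions
\begin{equation}\label{Eq_restrict}
Q\big(P,(0,z')\big)=B_0(z,z'),\qquad v(0,z)=-q''(z)/6.
\end{equation}
The remainders have degree less than $M$ in $x,x'$ and less than $n$ in
$z,z'$. Denote their coefficients by $Q_{IJ}$ and $v_I$, where $I,J$ index
the monomials, and put $\partial_I:=\partial/\partial c_I$.

\begin{proposition}\label{Prop_PDE}
There is a holomorphic function $w$ on $U$ such that
\[
\mathcal A:=\sum_{I,J}Q_{IJ}\partial_I\partial_J+\sum_Iv_I\partial_I-w
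\]
annihilates $D^{-1/6}$.
\end{proposition}

\begin{proof}
Let $f$ be generic and $\sigma$ arbitrary. Since $f_z(P_i)=f_x(P_i)=0$, we
have for $i\ne j$
\begin{equation}\label{Eq_Qcrit}
Q(P_i,P_i)=u_i\,(xf_{xzz}-f_{zz})(P_i),\qquad
Q(P_i,P_j)=u_jx_iK_{ij}+u_ix_jK_{ji},
\end{equation}
where
\[
K_{ij}:=\frac{f_z(x_j,z_i)}{(z_i-z_j)(x_j-x_i)}.
\]
By \eqref{Eq_du} it follows that
$D^{-\sigma}\sum Q_{IJ}\partial_I\partial_JD^\sigma=\sum_i\varrho_i/u_i$, with
\begin{equation}\label{Eq_rho}
\varrho_i=2\sigma^2x_i\sum_{j\ne i}K_{ij}
+\sigma(\sigma-1)(xf_{xzz}-f_{zz})(P_i)-\sigma T_i.
\end{equation}
Here $T_i$ is the contraction of $\mathsf H_i^{-1}$ with the matrix of mixed
derivatives $\nabla_P\nabla_{P'}Q$ at $(P_i,P_i)$.

We compute $\varrho_i$ when the constant term of $f$ is chosen so that
$u_i=0$. With $\xi=x-x_i$ and $\eta=z-z_i$, write
\[
f=\tfrac12(A\xi^2+2C\xi\eta+E\eta^2)
+e_0\xi^3+e_1\xi^2\eta+e_2\xi\eta^2+e_3\eta^3+\cdots,
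\]
and put
\[
m:=-\frac CE,\qquad e:=e_0+e_1m+e_2m^2+e_3m^3,\qquad
Y:=\frac{E^2e}{AE-C^2}+me_3.
\]

First evaluate $\Theta(P_i)$ by residues. The sum over $k$ is the trace of a
differential on the curve $f_z=0$, so branch points of the $\zeta_k$
contribute nothing. The residue at $x_j$ is $K_{ij}$. At $x_i$ only the
branch $\zeta$ through $P_i$ contributes, because $f_z(P_i)=0$. On this
branch, with $\xi'=x'-x_i$,
\[
h(x')=\frac{AE-C^2}{2E}\,\xi'^2+e\,\xi'^3+\cdots,\qquad
\frac{f_z(x',z_i)}{z_i-\zeta(x')}=E+(2e_2+3me_3)\xi'+\cdots.
\]
The residue is $2e_2+3Y$, and so
\begin{equation}\label{Eq_Ksum}
\sum_{j\ne i}K_{ij}=\Theta(P_i)-2e_2-3Y.
\end{equation}

Next, if $f=\sum_kF_k(\xi)\eta^k$, then modulo $\eta^2$ and $\eta'^2$,
\[
B_x=(F_1^2-2F_0F_2)+(F_1F_2-3F_0F_3)(\eta+\eta')
+(2F_2^2-2F_1F_3-4F_0F_4)\eta\eta'.
\]
The relevant coefficients of $Q$ are therefore
\begin{align*}
[\xi\xi']\,Q&=-x_i(2Ce_1-Ee_0-Ae_2)+\tfrac12AE-C^2,\\
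[\xi\eta']\,Q=[\eta\xi']\,Q&=-x_i\big(Ce_2+\tfrac12Ee_1-\tfrac32Ae_3\big),\\
[\eta\eta']\,Q&=-x_i(2Ee_2-2Ce_3)+\tfrac12E^2.
\end{align*}
Multiply these by $E$, $-2C$ and $A$, add, and divide by $AE-C^2$. This gives
$T_i=x_i(Y-e_2)+E$. Together with \eqref{Eq_rho} and \eqref{Eq_Ksum},
\[
\varrho_i=-\sigma(6\sigma+1)x_iY+2\sigma^2x_i\Theta(P_i)
-\sigma(2\sigma+1)x_ie_2-\sigma^2E.
\]
For $\sigma=-1/6$ the term containing $Y$ disappears, and
$\varrho_i=v(P_i)/6$.

Now define $w$ by $\mathcal AD^{-1/6}=0$, so that
$w=\sum_i(\varrho_i-v(P_i)/6)/u_i$. The function $D^2w$ is a polynomial in
$c_{00}$, with coefficients holomorphic in the other variables. We have shown
that it is divisible by the monic polynomial $D^2$ for a dense set of values
of those variables. Hence it is always divisible, and $w$ is holomorphic.
\end{proof}

The construction is compatible with the scaling
$f\mapsto\la^nf(x/\la,z/\la)$, and $\mathcal A$ lowers weights by $2$.

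We record two consequences of \eqref{Eq_Qcrit}, whose derivation needs only
$x_i\ne x_j$. The pairs $(f,P)$ with $f(P)=f_x(P)=f_z(P)=0$ form a submanifold
cut out transversally by these equations, and $Q(P,P)$ vanishes on it. The
same holds for $Q(P,P')$ and two singular points with $x\ne x'$. Thus,
locally and with holomorphic coefficients,
\begin{equation}\label{Eq_ideal}
\begin{aligned}
Q(P,P)&\in\big(f(P),\nabla f(P)\big),\\
Q(P,P')&\in\big(f(P),\nabla f(P),f(P'),\nabla f(P')\big)
\quad\text{if $x\ne x'$}.
\end{aligned}
\end{equation}
In the same way $\chi_f(x)\in(f_x,f_z)$.

\subsection{Curves close to a singular curve}

We consider two types of \emph{marking} $\theta$, always with $\abs{x_0}<R$.
A marking of type I is a real triple $(x_0,z_0,m)$. For it, let $g_{ij}$ be
the coefficient of $\xi^i\eta^j$ in $f(x_0+\xi,z_0+m\xi+\eta)$, and put
\[
N(f,\theta):=\max_{i+2j<4}\abs{g_{ij}}^{1/(4-i-2j)}.
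\]
A marking of type II is a point $P=(x_0,z_0)\in\C^2$ with $x_0\notin\R$. For
it, put
\[
N(f,\theta):=\max\big\{\abs{f(P)}^{1/2},\abs{f_x(P)},\abs{f_z(P)}\big\}.
\]

\begin{lemma}\label{Lem_thin}
The measure $\abs D^{-1/6}\dd f$ is locally finite on $U_\R$. Suppose that
$N(f_0,\theta_0)=0$. The set of real $f$ near $f_0$ such that
$N(f,\theta)\le\eps$ for some $\theta$ near $\theta_0$ has measure
$O(\eps^{13/2})$ in type \textup I, and $O(\eps^{13/4})$ in type \textup{II}.
\end{lemma}

\begin{proof}
We first work over $\C$. In type II this means replacing $(P,\bar P)$ by
independent points $(P,P')$, with $N$ the maximum over both. Up to constants,
$N(f,\theta)\le\eps$ says in type I that $f=O(\eps^4)$ on the bidisc
$\abs\xi\le\eps$, $\abs\eta\le\eps^2$. In type II it says that $f=O(\eps^2)$
on the bidiscs of radius $\eps$ about $P$ and $P'$.

Regard $U$ as a subset of $V_{n'}$, where $n'=M+n$. A projective
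transformation depending holomorphically on $\theta$ moves the marking to
coordinate position. In Proposition~\ref{Prop_int}(ii) the bound for $\kappa$
is then
\[
4+\tfrac56(3+2+1+2)=\tfrac{32}3\quad\text{in type I},\qquad
2\big(2+\tfrac56(1+1)\big)=\tfrac{22}3\quad\text{in type II}.
\]
Take $\kappa=21/2$ and $\kappa=29/4$ respectively. Then
$\abs{\Disc g}^{-1/3}N(g,\theta)^{-2\kappa}$ is locally integrable in
$(g,\theta)$, for $g\in V_{n'}$.

We transfer this to $U$. For $g$ near $f_0$ let $W$ be its Weierstrass
polynomial of degree $n$ in $z$ over $\abs x\le R$. Let $\Pi(g)\in U$ be the
remainder of $W$ modulo $x^{n+1}\chi_W(x)^3$. The map $\Pi$ is holomorphic and
is the identity on $U$, so it is a submersion near $f_0$. Since
$\chi_W\in(W_x,W_z)$, Nakayama's lemma shows that $W$ and $\Pi(g)$ have the
same critical points, with the same multiplicities and values. Hence
$\Disc g$ vanishes wherever $D(\Pi(g))$ does. As $D\circ\Pi$ has no repeated
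factor, it divides $\Disc$.

Moreover, $W-\Pi(g)$ lies in the cube of the Jacobian ideal of $\Pi(g)$, and
$g$ is a unit times $W$. The description of $N$ by bidiscs therefore gives
$N(g,\theta)\le CN(\Pi(g),\theta)$. It follows that
$\abs D^{-1/3}N^{-2\kappa}$ is integrable near $(f_0,\theta_0)$. By
Lemma~\ref{Lem_real}, $\abs D^{-1/6}N^{-\kappa}$ is integrable over real
$(f,\theta)$. The same argument without $N$ proves local finiteness.

Finally, if $N(f,\theta)\le\eps$, then $N(f,\theta')\le C\eps$ on a set of
markings $\theta'$ of volume at least $c\,\eps^4$. In type I, move the point
by $\eps$ along the line and by $\eps^2$ vertically, and change the slope by
$\eps$. In type II, move $P$ by $\eps$ in $\C^2$. The measure in question is
thus $O(\eps^{\kappa-4})$.
\end{proof}

\subsection{The equation in the sense of distributions}

Let $\widetilde H$ be the closed set of $f\in U_\R$ for which $f(x,\cdot)$ is
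real-rooted when $-R\le x\le R$. By \eqref{Eq_star}, a form of degree $n$ in
$U_\R$ lies in $\widetilde H$ exactly when it lies in $H_n$. Put
$\rho:=1_{\widetilde H}\abs D^{-1/6}$.

\begin{theorem}\label{Thm_weak}
We have $\mathcal A\rho=0$ as a distribution on $U_\R$.
\end{theorem}

\begin{proof}
Let $\mathcal T:=\mathcal A\rho$. By (H1), $1_{\widetilde H}$ is locally
constant where $D\ne0$. So $\mathcal T$ is supported on
$\widetilde H\cap\{D=0\}$, by Proposition~\ref{Prop_PDE}.

Suppose first that the singular points of $f_0\in\widetilde H$ in $\abs x<R$
are all real nodes. Their critical values $u_1,\dots,u_k$ are part of a
coordinate system near $f_0$. There $\rho$ is a sum, over some of the
orthants, of terms $g\prod_i(\pm u_i)_+^{-1/6}$ with $g$ analytic. The
distributions $u_+^\la$ with $\la\notin\mathbb Z$ obey the formal rules for
differentiation and for multiplication by $u$. So $\mathcal A$ maps each term
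to $\tilde g\prod_i(\pm u_i)_+^{-13/6}$ with $\tilde g$ analytic. As
$\tilde g$ vanishes on the orthant, it is zero. Thus $\mathcal T=0$ near $f_0$.

Let $Z$ be the set of $f\in\widetilde H$ having a singular point in
$\abs x<R$ which is not a real node. A nonreal singular point has nonreal
$x$-coordinate. By (H2), every $f\in Z$ therefore has a marking $\theta(f)$
with $N(f,\theta(f))=0$. Choose $\theta(f)$ semialgebraically, and stratify
$Z$ into finitely many analytic manifolds, satisfying the frontier condition,
on each of which $\theta$ is analytic and of one type \cite[Chapter 9]{BCR}.

Suppose that $\mathcal T\ne0$. Take a stratum $Z_0$ of largest dimension
meeting $\supp\mathcal T$, and a point $f_0$ of the intersection. Near $f_0$
the support lies in $Z_0$. Extend $\theta$ smoothly from $Z_0$ to a
neighbourhood of $f_0$. The quantities defining $N(f,\theta(f))$, split into
real and imaginary parts in type II, become smooth real functions $g_a(f)$
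vanishing on $Z_0$. Let $w_a$ be such that $g_a$ enters $N$ as
$\abs{g_a}^{1/w_a}$. Put
\[
\psi_\eps:=\prod_a\psi(g_a/\eps^{w_a}),
\]
where $\psi$ is a bump function equal to $1$ near $0$. Then $\psi_\eps=1$
near $Z_0$. For a test function $\phi$ supported near $f_0$ we get
\begin{equation}\label{Eq_cut}
\langle\mathcal T,\phi\rangle=\langle\mathcal T,\phi\psi_\eps\rangle
=\int\rho\,\mathcal A^*(\phi\psi_\eps).
\end{equation}
Write $\{g,g'\}:=\sum Q_{IJ}\,\partial_Ig\,\partial_Jg'$. On the support of
$\psi_\eps$ we have $N=O(\eps)$ and
\[
\abs{\mathcal A^*(\phi\psi_\eps)}\le C\Big(\sum_a\eps^{-w_a}
+\sum_{a,b}\eps^{-w_a-w_b}\abs{\{g_a,g_b\}}\Big).
\]

In type I, the only terms that could exceed $O(\eps^{-6})$ come from the
pairs $(g_{00},g_{00})$ and $(g_{00},g_{10})$. Let $P$ be the marked point.
Moving the marking changes $g_{00}$ at the rate
$O(\abs{\nabla f(P)})=O(\eps^2)$. It changes $g_{10}$ at the rate
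$O(\abs{g_{20}}+\abs{g_{11}}+\abs{g_{01}})=O(\eps)$. By \eqref{Eq_ideal} and
the symmetry of $Q$,
\begin{align*}
\{g_{00},g_{00}\}&=Q(P,P)+O(\eps^2)=O(\eps^2),\\
\{g_{00},g_{10}\}&=\tfrac12\partial_\xi\big(Q(P,P)\big)+O(\eps)=O(\eps).
\end{align*}
Hence $\mathcal A^*(\phi\psi_\eps)=O(\eps^{-6})$, and \eqref{Eq_cut} is
$O(\eps^{1/2})$ by Lemma~\ref{Lem_thin}.

In type II, the only terms that could exceed $O(\eps^{-3})$ involve
$g=f(P)$ and $\bar g$ alone. Moving $P$ changes $g$ at the rate $O(\eps)$. By
\eqref{Eq_ideal},
\[
\{g,g\}=Q(P,P)+O(\eps)=O(\eps),\qquad
\{g,\bar g\}=Q(P,\bar P)+O(\eps)=O(\eps).
\]
Hence $\mathcal A^*(\phi\psi_\eps)=O(\eps^{-3})$, and \eqref{Eq_cut} is
$O(\eps^{1/4})$.

In both cases $\mathcal T$ vanishes near $f_0$, a contradiction.
\end{proof}

\section{The Selberg integral for plane curves}\label{Sec_proofs}

\subsection{Proof of Theorem~\ref{Thm_DA} up to a constant}

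For a monic polynomial $q$ with roots $b_1,\dots,b_n$, consider the generator
of Dyson's Brownian motion
\[
L_\gamma:=\sum_i\partial_{b_i}^2
+2\gamma\sum_{i\ne j}\frac{\partial_{b_i}}{b_i-b_j}.
\]
It has polynomial coefficients when written in the coefficients of $q$, since
\[
\sum_i\partial_{b_i}q(z)\,\partial_{b_i}q(z')=B_0(z,z'),\qquad
L_\gamma\,q(z)=-\gamma q''(z).
\]
Because $\dd q=\abs{\Delta(b)}\dd b$, the divergence-form operator with this
symbol is $L_{1/2}$. So the divergence of the kernel $B_0$ is $-q''/2$.

\begin{lemma}\label{Lem_inv}
Let $\phi(q)$ and $\Psi(p)$ be smooth functions of the coefficients with
compact support, where $\Psi$ is supported on polynomials with simple real
roots. Then
\[
\int_{H_n}(L_{5/6}\phi)(q)\,\Psi(p)\abs{\Disc f}^{-1/6}\,\dd f=0.
\]
\end{lemma}

\begin{proof}
We may assume that $\Psi$ has small support, and replace $\Disc$ by $D$. The
set of $f\in H_n$ with $q\in\supp\phi$ and $p\in\supp\Psi$ is compact. Let
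$\Lambda$ be a cutoff in the lower coefficients equal to $1$ near this set,
and choose $U$ large enough to contain its support. Scale the upper
coefficients as $c_{ij}=\eps^{i+j-n}\tau_{ij}$, and let $\omega(\tau)$ be a
bump function of integral $1$. We apply Theorem~\ref{Thm_weak} to
\[
F_\eps:=\phi(q)\,\Psi(p)\,\omega(\tau)\,\Lambda.
\]
For small $\eps$, compactness shows that $\Lambda=1$ near
$\widetilde H\cap\supp F_\eps$.

The first-order part of $\mathcal A^*$ has coefficients
$2\sum_J\partial_JQ_{IJ}-v_I$. By \eqref{Eq_restrict}, no second-order term
mixes a coefficient of $q$ with any other coefficient. The terms that
differentiate $\phi$ have symbol $B_0$ and drift
\[
2\big({-\tfrac12}q''\big)+\tfrac16q''=-\tfrac56q'',
\]
so they add up to $L_{5/6}$.

All other terms are $O(\eps^2)$. Indeed, a holomorphic function on $U$ of
weight $-k<0$ is $O(\eps^k)$ on $\supp F_\eps$, as its power series in the
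lower and upper coefficients shows. A derivative in a coefficient of weight
$-k\le0$ costs a factor $\eps^{-k}$, and $\mathcal A^*$ lowers weights by
$2$. Therefore
\[
\mathcal A^*F_\eps=(L_{5/6}\phi)\,\Psi\,\omega\,\Lambda+O(\eps^2)
\quad\text{on $\widetilde H$}.
\]

Integrate against $\rho$ in the variables $(f,\tau)$, where now $f$ is a form
of degree $n$. Where $D(f)\ne0$, the density converges to
$1_{H_n}\abs{D(f)}^{-1/6}$ as $\eps\to0$. By Proposition~\ref{Prop_int}(i)
and Lemma~\ref{Lem_UI} it is uniformly integrable along some sequence
$\eps\downarrow0$. The limit along this sequence gives the claim.
\end{proof}

From now on $\gamma=5/6$. Fix $\Psi\ge0$, and let $\mathfrak m$ be the image of
$\Psi(p)\abs{\Disc f}^{-1/6}\dd f$ on $H_n$ under $f\mapsto q$. It is locally
finite, by properness and integrability. Under the scaling of $y$, the
measure $\dd f$ has degree $n(n+1)(n+2)/6$ and $\Disc f$ has degree
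$n(n-1)^2$. Hence $\mathfrak m$ is homogeneous in $b$ of degree
\[
d=\frac{n(5n+1)}6=n+\gamma n(n-1),
\]
which is also the degree of $\abs{\Delta(b)}^{2\gamma}\dd b$.

By homogeneity, Lemma~\ref{Lem_inv} extends to
$\phi=F\mathrm e^{-\abs b^2/2}$, where $F$ is a symmetric polynomial,
homogeneous of degree $k$. Put
$[F]:=\int F\mathrm e^{-\abs b^2/2}\dd\mathfrak m$. We have
\[
L_\gamma\phi=\big(L_\gamma F-(2k+d)F+\abs b^2F\big)\mathrm e^{-\abs b^2/2}
\quad\text{and}\quad[\abs b^2F]=(k+d)[F].
\]
So $k[F]=[L_\gamma F]$, which determines all moments from $[1]$. The measure
$\abs{\Delta(b)}^{2\gamma}\dd b$ satisfies the same recursion. With the
Gaussian weight both measures are determined by their moments, so they are
proportional.

The $p$ with a multiple root form a null set. The image of
$\abs{\Disc f}^{-1/6}\dd f$ under $f\mapsto(p,q)$ is therefore the product
of a measure in $p$ with $\abs{\disc q}^{1/3}\dd q$. The symmetry
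$x\leftrightarrow y$ now gives \eqref{Eq_DA}, with some constant $C_n$ in
place of the product of gamma functions.

\subsection{The constant}

Write $f_j=\ell_jg_j$ with $g_j$ monic of degree $j$. Then $\ell_n=1$,
$g_n=q$, $p=\sum_j\ell_jz^j$ and
\[
\dd f=\dd p\,\dd q\prod_{j=1}^{n-1}\abs{\ell_j}^j\,\dd g_j.
\]
Let $\Phi$ be the indicator function of the set on which
$\ell_j=\eps^{(n-j)^2}\la_j$ with $1\le\la_j\le2$ for $j<n$, and $q$ lies in a
small closed ball of polynomials with simple real roots. For small $\eps$ the
roots of $p$ are negative, of orders $\eps,\eps^3,\dots,\eps^{2n-1}$, and
$\abs{\disc p}\sim\prod_{j=1}^{n-1}\ell_j^2$. By Lemma~\ref{Lem_GKZ},
\begin{equation}\label{Eq_Geps}
\Disc f=G_\eps\prod_{j=1}^{n-1}\ell_j^{6j-4},
\end{equation}
where $G_\eps$ is analytic in $(\la,g,\eps)$ and $G_0=\pm G(g)$.

Next we find the limit of the domain of integration. If $f\in H_n$, write
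$f=\det(z+xA+yB)$ with $A$ diagonal, its entries positive and decreasing.
Expanding in $x$ shows that $g_j$ is a convex combination of characteristic
polynomials of $j\times j$ principal submatrices of $-B$. The weight of the
last such submatrix tends to $1$, and $B$ is bounded in terms of $q$. So $g$
stays bounded, and in any limit $g_j$ interlaces $g_{j+1}$ for all $j$.

Conversely, let $g$ be an interlacing sequence with $G(g)\ne0$. Choose a real
symmetric $B$ such that the last principal submatrices of $-B$ have
characteristic polynomials $g_j$. The resulting hyperbolic forms have
coordinates tending to $g$. Since $G_\eps\ne0$ on a fixed ball about $g$, the
whole ball is hyperbolic for small $\eps$. The indicator function of the
domain thus converges almost everywhere to that of the interlacing sequences.

Both sides of \eqref{Eq_DA} contain the factor
$\prod_{j=1}^{n-1}\ell_j^{2/3}\,\dd p$. By Proposition~\ref{Prop_int}(i) and
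Lemma~\ref{Lem_UI} we may pass to the limit. After integration over the ball
of $q$'s, $C_n\abs{\disc q}^{1/3}$ then agrees with
\[
\int\prod_{j=1}^{n-1}\abs{\Res(g_j,g_{j+1})}^{-1/6}
\prod_{j=2}^{n-1}\abs{\disc g_j}^{-1/3}\,\dd g_1\cdots\dd g_{n-1},
\]
taken over interlacing sequences. The Dixon--Anderson integral \cite{And,Dix}
over the $g_{j-1}$ interlacing $g_j$ is
\[
\int\abs{\Res(g_{j-1},g_j)}^{\gamma-1}\,\dd g_{j-1}
=\frac{\Gamma(\gamma)^j}{\Gamma(j\gamma)}\abs{\disc g_j}^{\gamma-1/2}.
\]
Applying it for $j=2,\dots,n$ in turn gives
$C_n=\prod_{j=1}^n\Gamma(\gamma)^j/\Gamma(j\gamma)$. This completes the proof
of Theorem~\ref{Thm_DA}.

\begin{proof}[Proof of Proposition~\ref{Prop_rigid}]
Repeat this limit with the exponent $\sigma$, letting $\la$ range over
arbitrary boxes in $[1,2]^n$. By \eqref{Eq_Geps}, the limiting density in
$\la$ is a positive multiple of $\prod_{j=1}^{n-1}\la_j^{j+\sigma(6j-4)}$.
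For $\abs{\disc p}^\kappa\dd p$ it is a multiple of
$\prod_{j=1}^{n-1}\la_j^{2\kappa}$. Comparing $j=1$ and $j=2$ forces
$1+6\sigma=0$.
\end{proof}

\subsection{Proofs of Theorem~\ref{Thm_Selberg} and
Corollary~\ref{Cor_AFLT}}\label{Sec_Selberg}

Let $e_1,e_2,e_3$ be the standard basis of $\R^3$, and put $e:=e_1+e_2$. We
discard the null set on which $f(e)=0$, and define
\[
F(x,y,z):=f(ze-xe_1-ye_3)/f(e).
\]
The change of variables is unimodular. Let $s$ and $b$ be the roots of
$F(1,0,z)$ and $F(0,1,z)$. By G\aa rding's theorem, $f$ is stable if and only
if $F\in H_n$, $0\le s_i\le1$ and $b_i\ge0$ for all $i$. The values of
$f/f(e)$ at $e_1$, $e_2$, $e_3$ and $(1,1,1)$ are
\[
\prod_is_i,\qquad\prod_i(1-s_i),\qquad\prod_ib_i,\qquad\prod_i(1+b_i).
\]

Multiply the integrand of Theorem~\ref{Thm_Selberg} by $f(1,1,1)^{-\kappa}$,
where
\[
\kappa:=\sum_{i=1}^3(\alpha_i-1)-\frac{(n-1)^2}2+\binom{n+2}2
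=\alpha_1+\alpha_2+\alpha_3+3(n-1)\gamma.
\]
The result is homogeneous of degree $-\binom{n+2}2$ in $f$. We may therefore
integrate over the hyperplane $f(e)=1$ instead of $f(1,1,1)=1$. By
Theorem~\ref{Thm_DA}, the resulting measure on the ordered variables $s$ and
$b$ is
\[
C_n\prod_{i=1}^ns_i^{\alpha_1-1}(1-s_i)^{\alpha_2-1}b_i^{\alpha_3-1}
(1+b_i)^{-\kappa}\,\abs{\Delta(s)\Delta(b)}^{2\gamma}\,\dd s\,\dd b.
\]
The alphabet $t$ of the introduction is given by $t_i=b_i/(1+b_i)$. In the
variables $s$ and $t$ the measure is $C_n$ times the product of two Selberg
densities, with parameters $(\alpha_1,\alpha_2)$ and
$(\alpha_3,\alpha_1+\alpha_2+(n-1)\gamma)$. The integral thus converges
absolutely and equals
\[
C_n\,S_n(\alpha_1,\alpha_2;\gamma)\,
S_n\big(\alpha_3,\alpha_1+\alpha_2+(n-1)\gamma;\gamma\big).
\]
On substituting \eqref{Eq_Selberg}, the factors
$\Gamma(\alpha_1+\alpha_2+(n+j-2)\gamma)$ cancel and
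Theorem~\ref{Thm_Selberg} follows.

The average in Corollary~\ref{Cor_AFLT} splits in the same way. Each factor
is evaluated by the AFLT integral \cite{AFLT}, \cite[Theorem 1.1]{ARW}, which
says that $A_{\la\mu}(\alpha,\beta)$ is the average of
$P_\la[t]P_\mu[t+\beta/\gamma-1]$ with respect to the density in
\eqref{Eq_Selberg}. \qed

\section{Open problems}\label{Sec_open}

\subsection{Other surfaces}
The computation in Proposition~\ref{Prop_PDE} is local, and the degeneration
of Lemma~\ref{Lem_GKZ} has an analogue for other lattice polygons. For which
linear systems on surfaces is there a version of Theorem~\ref{Thm_DA}?

\subsection{Basic and elliptic analogues}
The Selberg and Dixon--Anderson integrals both have $q$-analogues and
elliptic analogues. We do not know what should replace
$\abs{\Disc f}^{-1/6}$ at these levels, since there are no roots in which to
factorise the discriminant.

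\subsection{Finite fields}
Theorem~\ref{Thm_Selberg} suggests summing a character of order six of
$\Disc f$ over the plane curves defined over a finite field. Can such a sum,
with suitable contributions from the singular curves, be evaluated as a
product of Gauss sums?

\end{document}
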